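\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem*{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{dfi}{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G_m}
\newcommand{\un}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\sC}{\mathscr C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
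\newcommand{\fr}{\mathfrak r}
\newcommand{\gp}{\mathrm{gp}}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator*{\colim}{colim}

\title{Fundamental classes of formally regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
D\'eglise, Jin and Khan attach to every smoothable lci morphism a fundamental class with coefficients in the motivic sphere spectrum. We prove that this class is an isomorphism, integrally and in all characteristics, whenever the source of the morphism is \emph{formally regular}. This is a condition on the cotangent complex, and it involves no noetherian or dimension hypothesis. It holds for regular local rings, valuation rings, perfect rings with arbitrary singularities, and all algebras with flat cotangent complex over these. A version with supports covers perfectoid rings. Conversely, invertibility of fundamental classes characterizes regularity among noetherian complete intersections. Resolution of singularities is not used.
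\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Historical background}
Grothendieck's absolute purity conjecture, proved by Gabber \cite{Fuj02}, says that the fundamental class of a closed immersion of regular noetherian schemes is an isomorphism in \'etale cohomology. The main theorem of D\'eglise, Jin and Khan \cite[Thm.~3.3.2]{DJK} provides the universal motivic form of this class. To every smoothable lci morphism $f:X\to Y$ of quasi-compact quasi-separated schemes it attaches a morphism
\[
\eta_f:\Th_X(L_f)\longrightarrow f^!\un_Y
\]
in $\SH(X)$, compatibly with composition and transverse base change. They show that $\eta_f$ is invertible if $X$ and $Y$ are smooth over a common base, or regular over a field \cite[Prop.~4.3.10]{DJK}. D\'eglise conjectured invertibility for all regular noetherian schemes \cite{Deg}.

\subsection*{Main problematic}
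The class $\eta_f$ exists without any noetherian hypothesis, and many lci morphisms of $p$-adic geometry are not noetherian. Typical examples are $W(R)\to R$ for a perfect ring $R$, and $A_{\inf}(R)\to R$ for a perfectoid ring $R$. These are not in general limits of morphisms of regular noetherian schemes: the perfection of a nodal curve is not even normal. We look for a condition on $X$ alone which forces $\eta_f$ to be invertible for every $f$ with source $X$.

\begin{dfi}
Let $R=F/J$ be a ring, where $F$ is a polynomial ring over $\ZZ$ on any set of variables, and let $a\in R$. We call $R$ \emph{formally regular along $a$} if:
\begin{itemize}
\item[(R1)] $J/J^2\otimes_RR/a$ is a flat Mittag-Leffler $R/a$-module (for instance a projective one);
\item[(R2)] $H_2(L_{k(x)/R})=0$ for every point $x$ of $\Spec R/a$.
\end{itemize}
For $a=0$ we say \emph{formally regular}. A scheme is formally regular if it has an open cover by spectra of formally regular rings.
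\end{dfi}

Condition (R1) is independent of the presentation, since $J/J^2$ is well defined up to free summands. For noetherian rings, (R2) is Andr\'e's criterion of regularity \cite{And}.

\subsection*{Main results}

\begin{thmi}[Theorems \ref{thm:noeth} and \ref{thm:main}]
Let $f:X\to Y$ be a smoothable lci morphism.
\begin{enumerate}
\item If $X$ is formally regular, or regular noetherian, then $\eta_f$ is an isomorphism.
\item If $X=\Spec R$ with $R$ formally regular along $a$, then $\iota^!(\eta_f)$ is an isomorphism, where $\iota:\Spec R/a\to X$ is the inclusion.
\end{enumerate}
\end{thmi}

Regular local rings, valuation rings and perfect rings are formally regular. The property passes to filtered colimits and to algebras with flat cotangent complex. Perfectoid rings are formally regular along $p$ (Proposition~\ref{prop:examples}). Among noetherian complete intersections the hypothesis is optimal.

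\begin{thmi}[Theorem \ref{thm:converse}]
Let $X$ be lci and of finite type over a regular noetherian scheme. Then $X$ is regular if and only if $\eta_i$ is invertible for every regular closed immersion $i$ whose source is an open subscheme of $X$.
\end{thmi}

The proof of the first theorem has four steps.
\begin{enumerate}
\item We define a substitute $\Lambda$ for nearby cycles, the logarithmic cohomology of the Riemann--Zariski space. We compute it on deformations of affine space over a truncated valuation ring, which need not admit a projection to a valuation ring.
\item The universal property of the sphere spectrum identifies $\Lambda$ with the actual nearby cycles. The noetherian case follows.
\item Let $\tau=0$ be a regular divisor in a regular arithmetic scheme. We show that the tube of radius $|\tau|^{1/2}$ around an \emph{arbitrary} closed subscheme of the divisor has constant nearby cycles (Theorem~\ref{thm:tube}). The radius does not depend on the singularities.
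\item A formally regular ring is approximated by quotients of ind-regular rings by idempotent ideals. For an idempotent ideal, the tubes of all radii coincide, so (iii) applies.
\end{enumerate}

\subsection*{Further applications}
The theorem extends to cellular coefficients, such as algebraic cobordism and motivic cohomology, and gives duality isomorphisms and Gysin triangles (Corollary~\ref{cor:coeff}, Example~\ref{ex:witt}). For a general perfectoid ring we obtain only the statement with supports in $p=0$. We do not determine whether every coherent regular ring is formally regular.

\subsection*{Related work}
For regular noetherian schemes, purity is known for algebraic K-theory \cite[Thm.~13.6.3]{CD} and for the rational sphere \cite{DFJK}. Jin recently proved it for the sphere with the residue characteristics inverted; see the account in \cite[\S2.2]{ChD}. Over discrete valuation rings it is known for motivic cohomology \cite{FS} and for the $\eta$-inverted sphere \cite{Ron}. Chen and Ding \cite{ChD} compare motivic cohomology with Borel--Moore homology by passing to valuation rings, assuming the recently announced resolution of singularities. A different non-noetherian notion of regularity is the $F$-smoothness of Bhatt and Mathew \cite{BM}.

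Our logarithmic cohomology is modelled on Kato--Nakayama spaces \cite{KN}. The relation between nearby cycles and tubes is due to Fujiwara in \'etale cohomology \cite{Fuj95}, and to Ayoub, Ivorra and Sebag for motives in characteristic zero \cite{AIS}. Section~\ref{ss:comparison} borrows the analytification of rigid motives \cite{Ayo}. Section~\ref{s:polydiscs} adapts the key polynomials of MacLane and Vaqui\'e \cite{Mac,Vaq}. Step (iii) is an arithmetic form of a property of Verdier specialization \cite{Ver}.

\subsection*{Contents}
Section~\ref{s:log} constructs $\Lambda$. Section~\ref{s:polydiscs} carries out step (i), and Section~\ref{s:nearby} steps (ii) and (iii). Section~\ref{s:main} contains the main results and the examples.

\subsection*{Conventions}
Schemes are quasi-compact and quasi-separated. As in \cite{DJK}, regular immersions are Koszul-regular, and smoothable morphisms are taken separated and of finite type. We write $\cF|_W$ for an inverse image. Monoids are commutative, cancellative and written multiplicatively. A \emph{$t$-ring} is a $\ZZ[t]$-algebra in which $t$ is a nonzerodivisor, and \emph{$t$-schemes} are defined likewise. For a function $\tau$ on a scheme $T$ we put $\Psi^\tau_T=j_*\un$, where $j$ is the inclusion of $\{\tau\ne0\}$. We abbreviate $\Psi^t$ to $\Psi$.

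\section{Logarithmic cohomology of Riemann--Zariski spaces}\label{s:log}

\subsection{The six operations}

\begin{num}
We use the following facts freely \cite[App.~C]{Hoy}. The categories $\SH(T)$ are compactly generated and depend only on $T_{\mathrm{red}}$. They satisfy Nisnevich descent, localization, and smooth and proper base change. Direct images preserve colimits. The functor $\SH$ is \emph{continuous}: it takes cofiltered limits with affine transition maps to colimits. In particular, base change holds for integral morphisms, and $\Psi^\tau$ commutes with such limits. On a scheme of finite Krull dimension, an object which vanishes at every point is zero \cite[Prop.~B.3]{BH}.
\end{num}

\begin{lm}\label{lm:milnor}
Let $a$ be an element of a ring $A$. Let $\fq$ be an ideal such that $a\fq=\fq$ modulo the $a$-power torsion of $A$. Then direct image from $\{a\neq0\}$ commutes with restriction to $V(\fq)$.
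\end{lm}

\begin{proof}
We may divide $A$ by its $a$-power torsion. Then $\fq$ is also an ideal of $A[1/a]$. Milnor excision \cite{EHIK} states that in this situation
\[
\SH(A)\simeq\SH(A[1/a])\times_{\SH(A[1/a]/\fq)}\SH(A/\fq).
\]
Write $u$ for the open immersions $\{a\ne0\}$. The right adjoint of the first projection sends $\cF$ to $(\cF,u_*(\cF|_{V(\fq)}))$, which is the claim.
\end{proof}

\subsection{Charts}

\begin{num}
For a $t$-scheme $T$, let $\Div_t^+(T)$ be the monoid of effective Cartier divisors dividing a power of $t$. A \emph{chart} on $T$ is a homomorphism $Q\to\Div^+_t(T)$ with $Q^\gp$ torsion-free. If $Q$ is finitely generated, a chart defines a morphism
\[
T\longrightarrow[\Spec\ZZ[Q]/\Spec\ZZ[Q^\gp]].
\]
Let $j$ be the inclusion of the torus in $\Spec\ZZ[Q]$. By smooth base change, $j_*\un$ is equivariant for the torus. By Zariski descent it therefore has an inverse image $\cL(T,Q)\in\SH(T)$. For general $Q$ we take the colimit over finitely generated submonoids. The construction is functorial in $(T,Q)$ and commutes with inverse image in $T$. It restricts to $\un$ on $\{t\ne0\}$, so there is a natural map $\cL(T,Q)\to\Psi_T$.
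\end{num}

\begin{lm}\label{lm:charts}\leavevmode
\begin{enumerate}
\item If the chart lifts to $Q\to\cO(T)$, then $\cL(T,Q)$ is the inverse image of $j_*\un\in\SH(\ZZ[Q])$.
\item Let $Q\to Q'$ be a surjection of charts such that $\ker(Q^\gp\to Q'^\gp)$ is generated by elements of $Q$. Then $\cL(T,Q)\simeq\cL(T,Q')$.
\item Let $Q\subset Q'$ be charts with the same group. Let $x$ be a point lying on the divisor of every element of $Q'$ other than $1$. Then $\cL(T,Q)|_x\simeq\cL(T,Q')|_x$.
\end{enumerate}
\end{lm}

\begin{proof}
Part (i) follows from continuity. In (ii) we may assume that $Q$ is finitely generated. Inverting the elements of $Q$ in the kernel gives the product of $Q'$ with a lattice, so the map of quotient stacks is an open immersion.

For (iii), we show that both sides are the cohomology over $x$ of the torsor under $\Spec\ZZ[Q^\gp]$ defined by the chart. It suffices to treat a finitely generated monoid $Q$ without units. Let $p:Y=\Spec\ZZ[Q]\to\Spec\ZZ$ be the projection and $o$ the fixed section. We must show that $p_*\cF=0$, where $\cF$ is the fibre of $j_*\un\to o_*o^*j_*\un$.

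We use the contraction argument of \cite{Spr}. A positive grading of $Q$ gives an action $\mu:\AA^1\times Y\to Y$ contracting $Y$ to $o$. As $\cF$ is equivariant and $o^*\cF=0$, the object $\mu^*\cF$ is the extension by zero of $\mathrm{pr}^*\cF$ from $\GG\times Y$. The resulting map $\mu^*\cF\to\mathrm{pr}^*\cF$ induces an $\AA^1$-homotopy from the identity of $p_*\cF$ to zero.
\end{proof}

\subsection{Riemann--Zariski spaces}

\begin{df}
A \emph{monomial ring} is a countable local $t$-ring $B$, with $t\in\fm_B$, together with a submonoid $P\subset B$ of \emph{monomials}. We require that $P$ contain $B^\times$ and $t$, that it be totally ordered by divisibility, and that every monomial divide a power of $t$ in $P$.

An element of $B[1/t]$ is \emph{negligible} if it lies in $\fq=\bigcap_nt^nB$. It is \emph{settled} if it is negligible or lies in $P^\gp$. The ring is \emph{valuative} if all its elements are settled.
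\end{df}

A monomial ring carries the chart $P/B^\times$. Let $\nu:P^\gp\to\mathbb R$ be the unique order-preserving homomorphism with $\nu(t)=1$, and put $I_\delta=\{a\in P:\nu(a)\ge\delta\}$. Note that $\fq$ is an ideal of $B[1/t]$. If $B$ is valuative, then $B/\fq$ is a valuation ring, and $B[1/t]$ is local with maximal ideal $\fq$.

\begin{num}
Let $\sC$ be the category of separated $t$-schemes of finite type over $\ZZ[t]$. A \emph{modification} is a proper morphism of $\sC$ which is invertible over $\{t\ne0\}$. Blow-ups of ideals containing a power of $t$ are cofinal among modifications \cite[I, 5.7.12]{RG}. For $T\in\sC$, let $\widetilde T$ be the limit of its modifications $T'$, a locally ringed spectral space. Put $\SH(\widetilde T)=\colim\SH(T')$. This is also the limit of the $\SH(T')$ along direct images.

The monoid $\Div^+_t(\widetilde T)=\colim\Div_t^+(T')$ is the positive cone of a lattice-ordered group, since blowing up produces greatest common divisors. Such a group is torsion-free. With $\pi:\widetilde T\to T$ the projection, we define
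\[
\Lambda_T=\pi_*\cL(\widetilde T,\Div_t^+(\widetilde T))\in\SH(T).
\]
This is functorial in $T$. For every chart $Q$ there are natural maps $\cL(T,Q)\to\Lambda_T\to\Psi_T$, invertible over $\{t\neq0\}$.

Let $v\in\widetilde T$ be a point with $t(v)=0$. Every finitely generated ideal of $\cO_v$ containing a power of $t$ is principal. Hence $\cO_v$ is valuative, its monomials being the divisors of powers of $t$. The map $\Div_t^+(\widetilde T)\to P/\cO_v^\times$ is surjective, as one sees by extending ideals and blowing up. It preserves greatest common divisors, so it satisfies the hypothesis of Lemma~\ref{lm:charts}(ii).
\end{num}

\begin{lm}\label{lm:detect}
Let $W$ be $T$ or $\AA^1_T$. An object $\cF$ of $\colim\SH(W\times_TT')$ which vanishes on $W\times_T\Spec k(v)$ for every $v\in\widetilde T$ is zero.
\end{lm}

\begin{proof}
The space $\widetilde T$ and its local rings have dimension at most $\dim T$. Hence $\cF$ vanishes on each $W\times_T\Spec\cO_v$. For $K$ compact, the sheaf on $\widetilde T$ of maps from $K$ to $\cF$ therefore has zero stalks. Sheaves on a spectral space of finite dimension are hypercomplete \cite[Thm.~3.12]{CM}, so this sheaf is zero.
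\end{proof}

\begin{prop}\label{prop:Lambda}
The objects $\Lambda_T$ are compatible with \'etale inverse images. They extend by continuity to all $t$-schemes, with the following properties.
\begin{enumerate}
\item They are compatible with direct image along blow-ups of finitely generated ideals containing a power of $t$, and along integral morphisms invertible over $\{t\ne0\}$.
\item If $B$ is valuative, then $\cL(B,P/B^\times)\simeq\Lambda_B$.
\end{enumerate}
\end{prop}

\begin{proof}
A local, essentially \'etale extension of a valuation ring is a valuation ring with the same value group. The same then holds for valuative rings. Let $W\to T$ be \'etale. By quasi-compactness, the schemes $W\times_TT'$ are thus cofinal among the modifications of $W$. The two objects $\cL$ on $\widetilde W$ agree by Lemmas \ref{lm:charts}(ii) and \ref{lm:detect}, and smooth base change gives the first claim. For a $t$-ring $A$ we define $\Lambda_A$ as the colimit over finitely generated $t$-subrings, and we glue.

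The morphisms in (i) are, locally on the target, limits with affine transition maps of modifications in $\sC$. For these the claim holds by definition.

For (ii), a map from $\Spec B$ to an object of $\sC$ lifts uniquely to every modification. By proper base change, $\Lambda_B$ is therefore the colimit of the $\cL(B,Q)$ over finitely generated charts $Q\to\Div_t^+(B)=P/B^\times$.
\end{proof}

\section{Twisted polydiscs}\label{s:polydiscs}

\subsection{Polydiscs and discs}

\begin{df}
A \emph{polydisc} of dimension $s$ and width $\delta>0$ consists of a countable $t$-ring $A$, a monomial subring $(C,P)$, and elements $Z_1,\dots,Z_s\in A$. We require that $I_\delta A\subset\fm_C$ and that
\[
A/I_\delta A=(C/I_\delta A)[Z_1,\dots,Z_s]
\]
be a polynomial ring. Its \emph{base} is $B=A/(Z_1,\dots,Z_s)$. Its \emph{closed fibre} is $\Spec A/\fm_CA=\AA^s_k$, where $k=C/\fm_C$. It carries the chart $P/C^\times$.
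\end{df}

No homomorphism $B\to A$ is given.

\begin{lm}\label{lm:sat}
Let $A$ be a polydisc and $g\in A$. Let $M\subset P^\gp$ satisfy $P\subset M=PM$ and $Mg\subset A$. The following are equivalent.
\begin{enumerate}
\item If $h\in A[1/t]$ and $gh\in A$, then $h\in MA$.
\item The map $g:MA/JMA\to A/JA$ is injective for every ideal $J$ of $P$.
\item This map is injective for $J=I_\delta$, and for $J=aP$ with $\nu(a)<\delta$.
\end{enumerate}
\end{lm}

\begin{proof}
Only (iii)$\Rightarrow$(i) needs proof. Choose $a\in P$ with $ah\in MA$, and note that $g\cdot ah\in aA$. If $\nu(a)<\delta$, we get $h\in MA$. Otherwise $ah\in bMA$ for some $b\in I_\delta$. Then either $a$ divides $b$ and we are done, or we replace $a$ by $a/b$. This terminates.
\end{proof}

\begin{num}\label{num:ops}
Taking $g=Z_i$ and $M=P$, we see that $A/Z_i$ is a $t$-ring, hence a polydisc. So the base $B$ is a monomial ring. The map $C\to B$ is surjective, has kernel contained in $I_\delta A$, and identifies the monomials modulo units. We will use three operations.

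\emph{Shrinking.} For $0<\delta'<\delta$, replacing $C$ by $C+I_{\delta'}A$ gives a polydisc of width $\delta'$ with the same base. Here and below, new units are added to $P$.

\emph{Slicing.} Let $\xi$ be a point of $\Spec k[Z_s]$. Localizing $C[Z_s]$, and its algebra $A$, at $\xi$ gives a polydisc of dimension $s-1$. Its closed fibre is the fibre of $\AA^s_k$ over $\xi$.

\emph{Colimits.} A \emph{refinement} $A\to A'$ is a map to a polydisc of dimension $s'\le s$ with the following properties: it induces a local map $C\to C'$, it preserves monomials and $Z_1,\dots,Z_{s'}$, and $A'[1/t]$ is a localization of $A[1/t]$. The colimit of a sequence of refinements of the same dimension and of widths at least $\delta$ is a polydisc of width $\delta$.
\end{num}

\begin{df}
A monomial ring $B$ is a \emph{disc} if the following hold.
\begin{itemize}
\item[(D1)] If $g,h\in B[1/t]$ and $gh\in B$, there is $c\in P^\gp$ with $cg\in B$ and $h/c\in B$.
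\item[(D2)] There are subsets $P^\gp=D_0\subset D_1\subset\cdots$ of $B[1/t]$ whose union contains every non-negligible element, with this property. For $g\in D_n\smallsetminus D_{n-1}$, $h\in B[1/t]$ and $N\geq0$, the element $h$ is congruent modulo $t^NB$ to a finite sum $\sum c_ig^i$ with $c_i\in D_{n-1}\cup\{0\}$.
\end{itemize}
\end{df}

Condition (D1) passes to filtered colimits. It holds if $B$ has \emph{leading terms}. By this we mean that there is a prime $\mathfrak p$ containing the nonunit monomials such that every non-negligible element of $B[1/t]$ lies in $P^\gp\cdot(B\smallsetminus\mathfrak p)$.

\begin{lm}\label{lm:disc}
If a polydisc has valuative base, then the base of each of its slices is a disc. The ring $\ZZ[t]_{(p,t)}$, with monomials the unit multiples of powers of $t$, is a disc.
\end{lm}

\begin{proof}
Put $Y=Z_s$ and $B_0=A/(Z_1,\dots,Z_{s-1})$. The base $B$ of the slice is a localization of $B_0$. We have $B_0/I_\delta B_0=\bar V[Y]$, where every nonzero element of $\bar V$ is the image of a monomial with $\nu<\delta$. A non-negligible element of $B_0$ leaves $I_\delta B_0$ after finitely many divisions by elements of $I_\delta$. Dividing once more by the coefficient of least value makes it nonzero in $k[Y]$. So $B$ has leading terms.

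Let $B_1$ and $\bar V_1$ be obtained from $B_0$ and $\bar V$ by inverting the monomials with $\nu=0$. The ring $\bar V_1$ is local with nil maximal ideal. Let $\kappa$ be its residue field. Let $D_n$ consist of the elements $ch$, where $c\in P^\gp$ and $h\in B_1$ has nonzero image of degree at most $n$ in $\kappa[Y]$. Then $D_0=P^\gp$, because $1+by$ is a unit of $B$ for $\nu(b)>0$ and $y\in B_1$.

In (D2) we may assume that $g,h\in B_1$ and that $g$ has degree $n$ in $\kappa[Y]$. By Hensel's lemma, $g$ is a unit times a monic polynomial of degree $n$ in $\bar V_1[Y]$. Euclidean division gives $h=\sum c_ig^i+bh'$ with $b\in I_\delta$ and $h'\in B_1$. Here each nonzero $c_i$ is the product of a monomial with $\nu<\delta$ and an element of $B_1$ whose image in $\kappa[Y]$ is nonzero of degree less than $n$. Such a $c_i$ stays in $D_{n-1}$ when an element of $I_\delta B_1$ is added to it. Iterating on $h'$ proves (D2).

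The ring $\ZZ[t]_{(p,t)}$ has leading terms with $\mathfrak p=(t)$. The same iteration applies, with the $p$-adic valuation modulo $t$ in place of the degree.
\end{proof}

\subsection{Toric modifications}

\begin{num}\label{num:key}
Let $A$ be a polydisc whose base $B$ satisfies (D1). A \emph{key element} is an unsettled $g\in B[1/t]$ such that, for all $h\in B[1/t]$ and all $N$,
\begin{equation}\label{eq:expansion}
h\equiv\sum c_ig^i \pmod{t^NB}\quad\text{for some } c_i\in P^\gp\cup\{0\}.
\end{equation}
Fix a key element $g$ and a small $\varepsilon>0$. Put $M=\{c\in P^\gp:cg\in B\}$. As $g$ is not negligible, $\nu(M)$ is bounded below. After multiplying $g$ by an element of $P^\gp$, we have $1\in M$ and $\nu(M)>-\varepsilon$.

Lift $g$ to $C$. If $a\in P$ and $a^{-1}\in M$, then $g\in aC+I_\delta A$, so $g/a\in C+I_{\delta-\varepsilon}A$. We shrink the width by $\varepsilon$ and call it $\delta$ again. Now $Mg\subset C$. In fact $Mg\subset\fm_C$, since $g$ is unsettled.

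Let $G=P^\gp\times\ZZ$. We write its elements as $cg^i$ and call $i$ the degree. Let $Q_0\subset G$ be the monoid generated by $P$ and $Mg$. It maps to $C$. For a monoid $Q$ with $Q_0\subset Q\subset G$, put
\[
A[Q]=A\otimes_{\ZZ[Q_0]}\ZZ[Q],\qquad B[Q]=B\otimes_{\ZZ[Q_0]}\ZZ[Q].
\]
Then $A[Q]/I_\delta=(B[Q]/I_\delta)[Z_1,\dots,Z_s]$.
\end{num}

\begin{lm}\label{lm:flat}
The rings $A[Q]$ and $B[Q]$ are $t$-rings.
\end{lm}

\begin{proof}
By (D1), condition (i) of Lemma~\ref{lm:sat} holds for $B$. Condition (iii) passes from $B$ to $A$, since $A/I_\delta A$ is a polynomial ring over $B/I_\delta B$. Thus $g:MA\to A$ is injective modulo $t$.

Write $Q=\coprod_iN_ig^i$. The modules $\ZZ[N_i]$ and $\ZZ[M]$ are zero or filtered unions of free $\ZZ[P]$-modules of rank one, and $\ZZ[Q_0]$ is the tensor algebra of $\ZZ[M]$. Hence $A[Q]$ is the cokernel of the map
\[
\bigoplus_iN_iMA\longrightarrow\bigoplus_iN_iA
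\]
which sends $x$ in degree $i$ to $gx$ in degree $i$ minus $x$ in degree $i+1$. Looking at the lowest component shows that this map is injective modulo $t$. Its target has no $t$-torsion, so neither has its cokernel. The proof for $B$ is the same.
\end{proof}

We give $A[Q]$ the chart $Q^\flat/C^\times$, where $Q^\flat$ consists of the elements dividing a power of $t$ in $Q$.

\begin{lm}\label{lm:outcome}
Suppose that $G=Q\cup Q^{-1}$ and $Q^\times\cap Q_0=C^\times$. Suppose also that $Q^\times$ is $C^\times$, or $C^\times q^\ZZ$ with $q$ of nonzero degree. The quotient of $B[Q]$ by $\fm_B$ and the nonunits of $Q$ is then $k$ or $k[q^{\pm1}]$. Let $\xi$ be a point of its spectrum.

Localizing $A[Q]$ at $\xi$ gives a refinement $A'$ of $A$ of the same dimension and width. Its base $B'$ satisfies \textup{(D1)}, the element $g$ is settled in $B'$, and
\begin{equation}\label{eq:bir}
B'[1/t]=P'^{\,\gp}\cdot B[1/t].
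\end{equation}
If $\xi$ is the generic point, then $B'$ is valuative.
\end{lm}

\begin{proof}
Take the preimage of $B[Q]/I_\delta$ in $A[Q]$, and localize it and $A[Q]$ at $\xi$. Let $P'$ be generated by $Q^\flat$ and the units. Adding $I'_\delta A'$ to the local subring gives a polydisc with base $B'=B[Q]_\xi$. The elements of $B[1/t]$ which become inverted lie in $P'^{\,\gp}$, whence \eqref{eq:bir}.

If $Q$ has no element of negative degree, then $g$ is negligible in $B'$, and $B'$ is valuative by \eqref{eq:expansion}.

Otherwise $g\in P'^{\,\gp}$. Let $h\in B[1/t]$ with $h\notin t^NB'$, and expand $h$ modulo $t^{N+1}B$. Divide by a term $c_ig^i$ of least value. The result lies in $B'$, and its reduction is a nonzero Laurent polynomial in $q$, because the terms have distinct degrees. (It is a nonzero constant if $Q^\times=C^\times$.) So $B'$ has leading terms. At the generic point these Laurent polynomials are units.
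\end{proof}

We call such an $A'$ an \emph{outcome} of $g$.

\begin{num}\label{num:elementary}
Call $Q$ \emph{admissible} if it is saturated in $G$, has units $C^\times$, and is of one of two types. Either it is generated by $P$ and elements of degree one, and then $Q^\flat=P$. Or it contains an element of negative degree, and then $Q^\flat=Q$. The monoid $Q_0$ is admissible. The \emph{origin} of $A[Q]$ is the closed subscheme $\AA^s_k$ defined by $\fm_C$ and the nonunits of $Q$.

Let $Q$ be admissible with $Q\cup Q^{-1}\ne G$. Choose $q\notin Q\cup Q^{-1}$ which is not a proper power in $G/C^\times$. If $Q$ is of the first type, choose $q$ of degree one. Let $Q_+$, $Q_-$ and $Q_\pm$ be the saturations of $Qq^\NN$, $Qq^{-\NN}$ and $Qq^\ZZ$.

No nontrivial power of $q$ lies in $Q$. It follows that $Q_+$ and $Q_-$ are admissible and that $Q_\pm^\times=C^\times q^\ZZ$. Every element of $G$ has a positive power in $P^\gp q^\ZZ$, so $Q_\pm$ satisfies the hypotheses of Lemma~\ref{lm:outcome}.

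Gluing $\Spec A[Q_+]$ and $\Spec A[Q_-]$ along $\Spec A[Q_\pm]$ gives an \emph{elementary modification} of $\Spec A[Q]$. By Lemma~\ref{lm:flat}, it is integral over the blow-up of $(t^N,t^Nq)$ for $N$ large. Its reduced fibre over the origin is $\PP^1_k\times\AA^s$, with coordinate $q$. Indeed, every element of $Q_+\smallsetminus C^\times q^\NN$ has a power divisible by a nonunit of $Q$, and similarly for $Q_-$.
\end{num}

\subsection{Reduction to valuative bases}

\begin{df}
A \emph{local theory} over a $t$-ring $A_0$ assigns functorially to every $t$-ring $A$ over $A_0$ with a chart $Q$ an object $\Theta(A,Q)\in\SH(A)$, subject to the following conditions.
\begin{enumerate}
\item It commutes with filtered colimits and with Zariski localization.
\item It inverts the changes of chart of Lemma~\ref{lm:charts}(ii).
\item For every elementary modification, $\Theta(A[Q])$ is the direct image of the object glued from $\Theta(A[Q_+])$ and $\Theta(A[Q_-])$.
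\end{enumerate}
\end{df}

\begin{lm}
The cone $\Phi$ of $\cL\to\Lambda$ is a local theory over $\ZZ[t]$.
\end{lm}

\begin{proof}
We check (iii). For $\Lambda$ it is Proposition~\ref{prop:Lambda}(i). For $\cL$, choose a free abelian group surjecting onto $P^\gp$, and replace all monoids by their preimages. Then $\cL(A[Q])$ is the inverse image of $\Psi_{\ZZ[Q]}$, and likewise for $Q_+$, $Q_-$ and $Q_\pm$. If $Q^\flat=Q$, this is Lemma~\ref{lm:charts}. For the first type we also use smooth base change, $\ZZ[Q]$ being a filtered union of polynomial rings over $\ZZ[P]$.

The elementary modification is the base change of $\Spec\ZZ[Q_+]\cup\Spec\ZZ[Q_-]\to\Spec\ZZ[Q]$. This morphism is integral over a projective one and is invertible over $\{t\ne0\}$. Proper base change concludes.
\end{proof}

\begin{prop}\label{prop:disc}
Let $A$ be a polydisc of dimension $s$ and width greater than $\delta_0\geq0$, whose base $B$ is a disc. Let $\Theta$ be a local theory over $A$. Assume that $\Theta$ vanishes on the closed fibre of every refinement of $A$ of dimension $s$ and width greater than $\delta_0$ with valuative base.

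Then $\Theta$ vanishes on the closed fibre of $A$. It also vanishes on the origin of $A[Q]$ whenever $Q$ is admissible for an unsettled element of $D_1$.
\end{prop}

\begin{proof}
By a \emph{class} we mean a morphism from a compact object to the restriction of $\Theta$ to a closed fibre or an origin. A class which remains nonzero at every stage of a filtered system remains nonzero in the colimit.

\emph{Step 1.} Let $g$ be a key element of a refinement of $A$, which we again denote by $A$, and suppose the width after shrinking is greater than $\delta_0$. We claim that a nonzero class $\alpha$ on the origin of an admissible $A[Q]$ remains nonzero on some outcome of $g$.

By Zorn's lemma, we may assume that $Q$ is maximal among the admissible monoids on whose origin $\alpha$ remains nonzero. If $Q\cup Q^{-1}=G$, we are done. Otherwise form an elementary modification, and let $\cF$ be the restriction of $\Theta$ to the fibre $\PP^1_k\times\AA^s$.

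By Lemma~\ref{lm:outcome} and the hypothesis, $\cF$ vanishes over the generic point of $\PP^1_k$. By localization and continuity, it is the direct sum of its restrictions over the closed points. So $\alpha$ is a nonzero map from a compact object to the direct sum of their direct images, and it remains nonzero over some closed point. By maximality this point is neither $0$ nor $\infty$. It therefore defines an outcome.

\emph{Step 2.} Suppose that there is a nonzero class $\alpha$ on the closed fibre of $A$. Enumerate the countable sets $D_1,D_2,\dots$ in turn. Assign to their elements positive numbers $\varepsilon$ with total sum less than $\delta-\delta_0$.

We construct successive refinements on which $\alpha$ remains nonzero and whose bases satisfy (D1) and \eqref{eq:bir}. Suppose that all elements of $D_{n-1}$ are settled in the current base, and let $g$ be the next element of $D_n$. If $g$ is unsettled, it is a key element, by (D2) and \eqref{eq:bir}. We then pass to the outcome given by Step 1, losing $\varepsilon$ in width. After running through $D_n$, we take the colimit.

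Finally take the colimit over $n$. Every element of $B[1/t]$ is now settled, so the base is valuative by \eqref{eq:bir}. The width is greater than $\delta_0$ and $\alpha$ is nonzero, a contradiction.

For the last assertion, start the enumeration with the given element of $D_1$, and start Step 1 from $Q$.
\end{proof}

\begin{thm}\label{thm:reduction}
Let $A$ be a polydisc of dimension $n$ and width greater than $\delta_0$, with valuative base. Let $\Theta$ be a local theory over $A$, and let $s\le n$. Assume that $\Theta$ vanishes on the closed fibre of every refinement of dimension $s$ and width greater than $\delta_0$ with valuative base. Then $\Theta$ vanishes on the closed fibre of $A$.
\end{thm}

\begin{proof}
We use induction on $n-s$. If $n>s$, it suffices to treat each slice of $A$. Its base is a disc by Lemma~\ref{lm:disc}, and the induction hypothesis allows us to apply Proposition~\ref{prop:disc}.
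\end{proof}

\begin{cor}\label{cor:acyclic}
The map $\cL\to\Lambda$ is invertible:
\begin{enumerate}
\item on the closed fibre of every polydisc with valuative base;
\item at the closed point of every disc $B$, and at the origin of $B[Q]$ for $Q$ admissible for an unsettled element of $D_1$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\Theta=\Phi$ and $s=\delta_0=0$, and use Proposition~\ref{prop:Lambda}(ii).
\end{proof}

\section{Nearby cycles of the sphere spectrum}\label{s:nearby}

\subsection{Comparison with logarithmic cohomology}\label{ss:comparison}

\begin{lm}\label{lm:smooth}
The objects $\Lambda_T$, for $T\in\sC$, are compatible with smooth inverse images.
\end{lm}

\begin{proof}
By Proposition~\ref{prop:Lambda}, it suffices to treat $p:\AA^1_T\to T$. As $T'$ runs over the modifications of $T$, the cones of $p^*\Lambda_{T'}\to\Lambda_{\AA^1_{T'}}$ are compatible with direct images. By Lemma~\ref{lm:detect}, we are reduced to the closed fibre of $\AA^1_S$, where $S=\cO_v$ is valuative. The ring $(1+tS[Y])^{-1}S[Y]$ is a polydisc of width $1$ with base $S$. So Corollary~\ref{cor:acyclic}(i) identifies both sides with $\cL$.
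\end{proof}

\begin{prop}\label{prop:section}
The map $\Lambda_T\to\Psi_T$ has a section which is natural in $T\in\sC$.
\end{prop}

\begin{proof}
Write $T_\eta=\{t\ne0\}$, and let $\sC_\eta\subset\sC$ consist of the schemes on which $t$ is invertible. A \emph{motivic spectrum} on $\sC$ or $\sC_\eta$ is a sequence of pointed $\AA^1$-invariant Nisnevich sheaves of spaces $F_n$, with equivalences $F_n\simeq\Omega_{\PP^1}F_{n+1}$. Restriction to smooth $T$-schemes gives objects of $\SH(T)$, functorial in $T$. By Lemma~\ref{lm:smooth} and smooth base change, $\Lambda$ and $\Psi$ arise in this way, with
\[
\Lambda_n(T)=\Map(\un_T,\Sigma^n_{\PP^1}\Lambda_T),\qquad\Psi_n(T)=E_n(T_\eta),\qquad E_n(U)=\Map(\un_U,\Sigma^n_{\PP^1}\un_U).
\]
Restriction to smooth $U$-schemes commutes with motivic localization and spectrification. So $E$ is the sphere spectrum on $\sC_\eta$. In other words, a map from $E$ to a motivic spectrum $F$ is the same as a point of $F_0(\ZZ[t^{\pm1}])$.

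For $U\in\sC_\eta$, let $h_U$ be the presheaf $T\mapsto\operatorname{Hom}(T_\eta,U)$ on $\sC$, and put $R_n(U)=\Map(h_U,\Lambda_n)$. We claim that $R$ is a motivic spectrum on $\sC_\eta$.

Modifications are monomorphisms in $\sC$, are stable under its fibre products, and are inverted by $\Lambda_n$. Hence $\Lambda_n$ is a sheaf for the topology generated by Nisnevich covers and modifications \cite[Cor.~C.2]{Hoy}. Covers below refer to this topology.

\emph{Descent.} It suffices to show that a Nisnevich cover $U'\to T_\eta$ acquires sections on a cover of $T$. Let $v\in\widetilde T$, and let $S$ be the henselization of $\cO_v$. Then $S[1/t]$ is a henselian local ring. Indeed, if $t(v)=0$, its maximal ideal $\fq$ is also a proper ideal of the henselian ring $S$. So $U'$ has a section over $S[1/t]$.

This section spreads out to an \'etale neighbourhood of the image of $v$ in some modification $T'$. For $T'$ large, the neighbourhood is completely decomposed at that image, hence over a constructible set containing it. The space $\widetilde T$ is compact for the constructible topology and surjects onto every $T'$. So finitely many such neighbourhoods form a Nisnevich cover of a common modification.

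\emph{Homotopy invariance.} We have $h_{U\times\AA^1}=h_U\times h_{\AA^1}$, and multiplication $\AA^1\times h_{\AA^1}\to h_{\AA^1}$ is an $\AA^1$-contraction.

\emph{Stability.} The monomorphism $\PP^1\to h_{\PP^1}$ is a cover, because a map $T_\eta\to\PP^1$ extends to the closure of its graph. Hence $\Omega_{\PP^1}R_{n+1}(U)\simeq\Map(h_U,\Omega_{\PP^1}\Lambda_{n+1})\simeq R_n(U)$.

This proves the claim. The functor $T\mapsto T_\eta$ is right adjoint to the inclusion of $\sC_\eta$, so precomposition with it is fully faithful. Thus the same construction applied to $\Psi$ gives $E$, and we obtain a map $R\to E$. The unit of $\Lambda_0(\ZZ[t])=R_0(\ZZ[t^{\pm1}])$ defines a section $E\to R$. Its adjoint $\Psi\to\Lambda$ is the required section.
\end{proof}

\begin{thm}\label{thm:comparison}
For every $t$-scheme $T$, the map $\Lambda_T\to\Psi_T$ is invertible.
\end{thm}

\begin{proof}
Let $\cF_T$ be the cone of the section. It is a natural direct summand of $\Lambda_T$, compatible with smooth inverse images and with direct images along modifications. Its vanishing depends only on the pair $(T,T_\eta)$.

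It vanishes for $(\AA^1_\ZZ,\GG)$. Indeed, there $\cL=\Psi$, and $\cL=\Lambda$ because the local rings along $t=0$ are valuative or discs.

It vanishes for $(\AA^n_\ZZ,\GG^n)$ by induction on $n$. This pair is a chart of the blow-up of $(\AA^{n-1}\times\AA^1,\GG^{n-1}\times\AA^1)$ along $x_{n-1}=x_n=0$. On the other chart $\cF$ vanishes by induction. The complement of that chart maps to the target by a closed immersion, and the direct image of $\cF$ is zero. Hence $\cF=0$ on the blow-up.

Now let $S$ be valuative. The monoid $P/S^\times$ is a filtered union of finitely generated free monoids $Q$ \cite[\S6.1]{GR}. Passing to faces, we may assume that $t=ux_1^{a_1}\cdots x_n^{a_n}$, where the $x_i$ lift the basis of $Q$, all $a_i$ are positive, and $u$ is a unit. Then $\cL(S,Q)\to\Lambda_S\to\cF_S$ factors through the inverse image of $\cF_{\GG\times\AA^n}=0$. As $\Lambda_S=\colim\cL(S,Q)$, the split epimorphism $\Lambda_S\to\cF_S$ kills every map from a compact object. So $\cF_S=0$. Lemma~\ref{lm:detect} and continuity finish the proof.
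\end{proof}

\subsection{Fundamental classes: noetherian case}

\begin{num}
For an element $\tau$ of a ring $B$, let $\Def(B,\tau)$ be the cone of the base change map $\tau^*\Psi_{\AA^1_\ZZ}\to\Psi^\tau_B$. It is supported on $V(\tau)$.
\end{num}

\begin{lm}\label{lm:class}
Let $i:\Spec R\to\Spec A$ be defined by a Koszul-regular sequence $z_1,\dots,z_c$ with $c\geq1$. Put $B_l=A[z_1/z_l,\dots,z_c/z_l]$, so that $B_l/z_l$ is a polynomial ring over $R$. Up to a shift, the cone of $\eta_i$ is the direct image of an object on $\PP^{c-1}_R$ whose restriction to the $l$-th chart is $\Def(B_l,z_l)$.
\end{lm}

\begin{proof}
The map $z:\Spec A\to\AA^c_\ZZ$ is transverse to the zero section $0$, whose fundamental class is invertible. By the transverse base change formula \cite[Thm.~3.3.2]{DJK}, $\eta_i$ is identified with the exchange map $z^*0^!\un\to i^!\un$. By localization, its cone is a shift of the cone of $z^*u_*\un\to u_*\un$, where $u$ denotes the complementary open immersions. By Koszul-regularity, the blow-up of $\Spec A$ along $\Spec R$ is the base change of the blow-up of $\AA^c$ at $0$. Factor $u$ through the blow-ups, and apply proper and smooth base change.
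\end{proof}

\begin{thm}\label{thm:noeth}
If $f$ is a smoothable lci morphism with regular noetherian source, then $\eta_f$ is invertible.
\end{thm}

\begin{proof}
By associativity and smooth purity, we may assume that $f$ is a closed immersion $i:Z\to Y$.

Suppose first that $Z=\Spec k$ for a field $k$. By Lemma~\ref{lm:class}, we must show that $\Def(B,t)=0$ for a $t$-ring $B$ with $B/t=k[Z_1,\dots,Z_s]$. Such a ring is a filtered union of countable subrings of the same kind, so we may assume it countable. Then $(1+tB)^{-1}B$ is a polydisc of width $1$, with $C$ the preimage of $k$ and $P=C^\times t^\NN$. Its base is valuative. Corollary~\ref{cor:acyclic}(i) and Theorem~\ref{thm:comparison} apply.

In general, let $\cF$ be the cone of $\eta_i$, and let $z\in Z$. Localize at $z$. The immersions of $z$ in $Z$ and in $Y$ are regular, and their classes are invertible by the first case. By associativity, $z^!\cF=0$.

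This implies $\cF=0$ by noetherian induction. Indeed, $\cF$ vanishes at the generic points, so it is the colimit of its parts with support in nowhere dense closed subsets, and these vanish by induction.
\end{proof}

\subsection{Tubes around singular subschemes}

\begin{num}\label{num:Theta}
Let $A\to T$ be a ring homomorphism and $\tau\in A$. Assume that $\Spec T/\tau\to\Spec A$ induces a closed immersion of reduced schemes, with image $V$. For an $A$-scheme $X$, let $\Theta(X)\in\SH(X)$ be the cone of
\[
\Psi^\tau_X|_V\longrightarrow\Psi^\tau_{X\otimes_AT}|_V,
\]
where we restrict to the preimages of $V$ and extend by zero. The construction $\Theta$ is continuous and Zariski local. It is compatible with direct image along proper or integral morphisms which are invertible over $\{\tau\ne0\}$.
\end{num}

\begin{lm}\label{lm:support}
In this situation, let $a,\sigma\in A$ with $\tau=a^e\sigma$ for some $e\ge0$. Let $\fr$ be an ideal with $\fr=a\fr+\sigma A$ and $V(\fr)\subset V$. Assume that $\Theta(A[w]/(a^m-\tau w))=0$ for all $m\geq1$. Then $\Theta(A)|_{V(\fr)}$ is a direct image from $\{a\ne0\}$.
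\end{lm}

\begin{proof}
The scheme $\{a^mx_0=\tau x_1\}\subset\PP^1_A$ has two charts, the one in the statement and $A_m=A[v_m]/(\tau-a^mv_m)$. On this scheme $\Theta$ is supported on $\{v_m=0\}=\Spec A/\tau$. So $\Theta(A)\simeq\Theta(A_m)|_{v_m=0}$.

Pass to the colimit $A_\infty$ along $v_m=av_{m+1}$. Let $\fq\subset A_\infty$ be generated by $\fr$ and all the $v_m$. Then $V(\fq)=V(\fr)$, and $a\fq=\fq$ modulo $a$-power torsion. Since $a$ divides $\tau$, the objects $\Psi^\tau$ on $A_\infty$ and on $A_\infty\otimes_AT$ are direct images from $\{a\neq0\}$. By Lemma~\ref{lm:milnor}, so are their restrictions to $V(\fq)$.
\end{proof}

\begin{df}\label{df:tube}
Let $\tau\in A$, and let $f=(f_1,\dots,f_r)$ be a family in $A$. Give the formal monomial $\tau^mf^n$, with $m\in\ZZ$ and $n\in\NN^r$, the weight $2m+|n|$. Let $H$ be the monoid consisting of $1$ and the monomials of positive weight. The \emph{tube} of $f$ is
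\[
T_f(A)=A\otimes_{\ZZ[\tau,f]}\ZZ[H].
\]
\end{df}

This is an overconvergent form of the domain $|f_i|\le|\tau|^{1/2}$. Every monomial of positive weight is nilpotent modulo $\tau$. So \ref{num:Theta} applies, with $V=V(\tau,f)$.

\begin{thm}\label{thm:tube}
Let $A$ be a regular ring essentially of finite type over $\ZZ$, and let $\tau$ be a nonzerodivisor with $A/\tau$ regular. Then $\Def(T_f(A),\tau)=0$ for every finite family $f$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:noeth} we have $\Def(A,\tau)=0$. So the claim is that $\Theta(A)=0$ for $T=T_f(A)$. By induction on the dimension, we may assume that $A$ is local, that its closed point lies in $V$, and that $\Theta$ vanishes away from the closed point. Observe that $\Theta(A')=0$ whenever the image of $A'$ in $A'[1/\tau]$ contains all monomials of positive weight. This is the case if $\tau$ divides every $f_i$ in $A'$.

\emph{Step 1: reduction to dimension one.} Extend $\tau$ to a regular system of parameters, and blow up the closed point. It suffices to show that $\Theta$ vanishes on the exceptional divisor. On the chart of $\tau$, this follows from the observation.

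Let $t$ be another parameter. After inverting the elements congruent to $1$ modulo $t$, its chart is a polydisc of width $1$ with valuative base and first coordinate $Z=\tau/t$. The $f_i$ are divisible by $t$, so they lie in $C$. As $t$ divides $\tau$, the construction $\Theta$ is a local theory over this polydisc, independent of the chart.

By Theorem~\ref{thm:reduction}, it suffices to treat a refinement $A'$ with the single coordinate $Z$, of width $\delta>1/2$, whose base $S=A'/Z$ is valuative. Where $Z$ is invertible, $\tau$ divides every $f_i$. So only the point $o=\{Z=0\}$ of the closed fibre remains. We note that
\begin{equation}\label{eq:small}
\ker(C'\to S)\subset ZI_\delta A',\qquad\text{and}\qquad\tau\mid (Zb)^2\ \text{ for } b\in I_\delta.
\end{equation}

\emph{Step 2: all $f_i$ are negligible in $S$.} Then $f_i\in ZI_\delta A'+t^mA'$ for every $m$. In $A'[w]/(t^m-\tau w)$, the $f_i$ therefore lie in $(Zb,\tau)$ for some $b\in I_\delta$. By \eqref{eq:small} and the observation, $\Theta$ vanishes on this ring.

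Apply Lemma~\ref{lm:support} with $a=t$ and $\sigma=Z$, taking for $\fr$ the preimage of the ideal of negligible elements of $S$. It shows that $\Theta(A')|_{V(\fr)}$ is a direct image from $\{t\ne0\}$. But $A'[1/t]$ is a localization of $A[1/t]$, on which $\Theta$ vanishes. Hence $\Theta(A')|_o=0$.

\emph{Step 3: some $f_i$ is not negligible in $S$.} The $f_i$ then generate the same ideal of $S$ as a monomial $a$ with $\nu(a)\ge1$. Let $B$ be the local ring of $A'$ at $o$. It is a disc by Lemma~\ref{lm:disc}, and $Z\in D_1$ is a key element with $Q_0=PZ^\NN$.

Let $Q$ be the saturation of the monoid generated by $Q_0$ and the elements $\tau^ma^n$ with $n\ge0$ and $2m+n>0$. Extending $\nu$ by $\nu(Z)=1/2$ makes these elements positive, so $Q^\times=B^\times$. Since $a^3/\tau\in Q$, the monoid $Q$ is admissible.

The image of $T_f(B)$ and the ring $B[Q]$ have the same integral closure in $B[1/\tau]$. To see this, let $v$ be a valuation of $B[1/\tau]$ which is nonnegative on $B$. The elements $h\in B$ with $nv(h)\ge mv(\tau)$ for all $n>2m\ge0$ form an ideal. By \eqref{eq:small} it contains $ZI_\delta B$. So it contains all the $f_i$ if and only if it contains $a$.

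Moreover, $\Spec B[Q]/\tau\to\Spec B$ is a closed immersion on reduced schemes, since the elements of $Q\smallsetminus Q_0$ are nilpotent modulo $\tau$. By base change for integral morphisms, $\Theta(B)|_o$ is therefore the cone of the lower map in the square
\[
\begin{array}{ccc}
\cL(B[Q],Q_0/B^\times)|_o&\longrightarrow&\cL(B[Q],Q/B^\times)|_o\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Psi^\tau_B|_o&\longrightarrow&\Psi_{B[Q]}|_o.
\end{array}
\]
Here $o$ also denotes the origin of $B[Q]$. The left map comes from viewing $Q_0/B^\times$ as a chart on $B$ relative to $\tau$.

The upper map is invertible by Lemma~\ref{lm:charts}(iii). The right map is invertible by Corollary~\ref{cor:acyclic}(ii) and Theorem~\ref{thm:comparison}. For the left map, note that $Z=0$ is a regular divisor in the regular scheme $\Spec B[1/t]$. Theorem~\ref{thm:noeth} and localization give an exact triangle
\[
i_*\Psi_S(-1)[-2]\longrightarrow\Psi_B\longrightarrow\Psi^\tau_B,
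\]
where $i:\Spec S\to\Spec B$. It receives a map from the inverse image of the analogous triangle on $\Spec\ZZ[P][Z]$, where $P$ is replaced by a torsion-free cover. On the first two terms this is the map $\cL\to\Psi$ for $S$ and for $B$. These are invertible at $o$, by Corollary~\ref{cor:acyclic} and Theorem~\ref{thm:comparison}. So the left map is invertible, and $\Theta(B)|_o=0$.
\end{proof}

\section{Main results and applications}\label{s:main}

\subsection{Formally regular rings}

\begin{num}\label{num:ML}
We recall some facts from \cite[II, \S2]{RG}. Projective modules are flat Mittag-Leffler. Flat Mittag-Leffler modules are stable under base change, extensions, pure submodules and directed unions of pure submodules, and the property descends along faithfully flat maps. Every finite subset of such a module lies in a countably generated projective pure submodule.

Let $N$ be the direct sum of a flat Mittag-Leffler module and a free module of infinite rank. By the Eilenberg swindle, every finite subset of $N$ lies in a finite free pure submodule.

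Call a finite sequence in $N$ \emph{independent} if it is a basis of a pure submodule. Every independent sequence extends to one whose span contains a given element. Indeed, its span is a direct summand of a finite free pure submodule containing that element. The complement is stably free, and it becomes free after adding unused basis vectors of the free summand of $N$.
\end{num}

\begin{num}\label{num:R2}
Let $R=F/J$ and $x\in\Spec R$, and let $\fm$ be the maximal ideal of the local ring of $F$ at $x$. Since $H_2(L_{k(x)/F})=0$, the Jacobi--Zariski sequence identifies $H_2(L_{k(x)/R})$ with the kernel of $J\otimes k(x)\to\fm/\fm^2$. Its vanishing is unaffected by extending the field $k(x)$.
\end{num}

\begin{prop}\label{prop:examples}\leavevmode
\begin{enumerate}
\item Let $R$ be formally regular along $a$. If $L_{R'/R}$ is a flat module placed in degree $0$, then $R'$ is formally regular along $a$.
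\item Filtered colimits of formally regular rings are formally regular.
\item Regular local rings, perfect $\mathbb F_p$-algebras and valuation rings are formally regular.
\item Perfectoid rings are formally regular along $p$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $N$ for the conormal module $J/J^2$ of a presentation.

(i) Choose $R[y]\twoheadrightarrow R'$, with conormal module $N''$. This module is a pure submodule of a free module, and there is an exact sequence $0\to N\otimes R'\to N'\to N''\to0$. This gives (R1). The Jacobi--Zariski sequence gives (R2).

(ii) Write $R=\colim R_j$ over a directed set. Choose presentations $F_j\to R_j$ such that each $F_j\to F_l$ is an inclusion of variables. By \ref{num:R2}, the maps $N_j\otimes R\to N_l\otimes R$ are injective on all fibres. A fibrewise injective map from a finite free module to a flat module is pure. By \ref{num:ML}, our maps are therefore pure, which gives (R1). Condition (R2) passes to the colimit.

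(iii) Regular rings essentially of finite type over $\ZZ$ are formally regular. Every regular local ring is a filtered colimit of these \cite{Pop}. Perfect rings have $L_{R/\mathbb F_p}=0$.

For valuation rings we use two results of Gabber and Ramero \cite[\S6.5]{GR}. For an extension of valuation rings $V\subset V'$, the complex $L_{V'/V}$ has homological Tor-amplitude in $[0,1]$. It is a flat module in degree $0$ if $V$ has algebraically closed fraction field.

Given $V$, choose an extension $V'$ with algebraically closed fraction field. Let $O\subset V'$ be the valuation ring induced on the algebraic closure of the prime field. Then $O$ is formally regular by (ii), and $V'$ is so by (i). The bound on Tor-amplitude makes $N\otimes V'\to N'$ a pure injection, so (R1) descends to $V$. Condition (R2) holds because every residue field of $V$ is a filtered colimit of quotients of a localization of $V$ by nonzerodivisors, or is the fraction field.

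(iv) We have $L_{R/\ZZ}\otimes^LR/p\simeq R/p[1]$ by \cite[Prop.~4.19]{BMS2}. Hence $N/p$ is free. The residue fields of characteristic $p$ are perfect, and their cotangent complexes over $R$ vanish by \cite[Lem.~3.14]{BMS1}.
\end{proof}

\subsection{Fundamental classes: general case}

Throughout this subsection, $\iota$ denotes the inclusion of $V(a)$.

\begin{prop}\label{prop:idempotent}
Let $A=\colim A_j$ be a filtered colimit of $\ZZ[\tau,a]$-algebras of finite type. Let $K\subset A$ be an ideal such that
\[
K=K^2+\tau K+aK.
\]
Assume that at the image of each point of $V(K,\tau,a)$, the rings $A_j$ and $A_j/\tau$ are regular and $\tau$ is a nonzerodivisor. Then $\iota^!\Def(A/K,\tau)=0$.
\end{prop}

\begin{proof}
Let $T$ be the colimit of the tubes $T_f(A)$ over the finite subsets $f$ of $K$. Then $\Spec T/\tau$ and $V(K,\tau)$ have the same reduction.

On this scheme, $\Def(T,\tau)$ is a filtered colimit of inverse images of objects $\Def(T_f(A_j),\tau)$. By Theorem~\ref{thm:tube} and openness of the regular locus, each of these vanishes near $V(a)$. Thus $\iota^!\Def(T,\tau)=0$.

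Sending every monomial $\tau^mf^n$ with $n\ne0$ to zero defines a surjection $T\to A/K$. Let $K'$ be its kernel, and let $\Theta$ be associated with this surjection as in \ref{num:Theta}. It remains to show that $\iota^!\Theta(T)=0$. By Lemma~\ref{lm:support} with $\sigma=\tau$ and $\fr=(\tau)$, it suffices to show that $\Theta$ vanishes on $T'=T[w]/(a^l-\tau w)$ for every $l$.

We have $K=K\cdot(K,\tau,a)^N$ for all $N$. As $\tau$ divides $a^l$ in $T'$, taking $N$ large gives $KT'\subset K\cdot(K,\tau)^2T'$. Modulo $\tau$-power torsion, every monomial generating $K'$ is thus a $T'$-linear combination of monomials with $n\neq0$ whose weight is larger by at least $2$. These are divisible by $\tau$ in $K'$.

Hence $K'T'=\tau K'T'$ modulo torsion. By Lemma~\ref{lm:milnor}, $\Psi^\tau_{T'}$ restricts to $\Psi^\tau_{T'/K'T'}$. This means that $\Theta(T')=0$.
\end{proof}

\begin{thm}\label{thm:main}
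Let $f:X\to Y$ be a smoothable lci morphism. If $X=\Spec R$ with $R$ formally regular along $a$, then $\iota^!(\eta_f)$ is invertible. If $X$ is formally regular, then $\eta_f$ is invertible.
\end{thm}

\begin{proof}
Both claims are Zariski local on $X$, and the second is the case $a=0$ of the first. By associativity and smooth purity, we may assume that $f$ is a closed immersion. By Lemma~\ref{lm:class} and Proposition~\ref{prop:examples}(i), it then suffices to prove that $\iota^!\Def(B,\tau)=0$, where $\tau$ is a nonzerodivisor of a ring $B$ and $R=B/\tau$ is formally regular along $a$.

Choose a polynomial ring $F$ over $\ZZ$ surjecting onto $B$, with infinitely many variables mapping to zero, and lift $a$ to $F$. Let $K_0$ be the kernel of $F[\tau]\to B$. As $\tau$ is a nonzerodivisor in $B$, the quotient $K_0/\tau K_0$ is the kernel $J$ of $F\to R$. So
\[
N=K_0/(K_0^2+\tau K_0+aK_0)
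\]
is the module of (R1), and \ref{num:ML} applies to it.

Let $d_1,\dots,d_n\in K_0$ be independent in $N$. Let $F'\subset F$ be a polynomial ring on finitely many of the variables such that $F'[\tau]$ contains $a$ and the $d_i$. By (R2) and \ref{num:R2}, the sequence $\tau,d_1,\dots,d_n$ is part of a regular system of parameters of $F'[\tau]$ at the image of every point of $V(K_0,\tau,a)$. This condition is open on $V(\tau,d_1,\dots,d_n)$. By quasi-compactness, it already holds on the image of $V(E_n,\tau,a)$ for some finite subset $E_n\subset K_0$ containing the $d_i$.

Starting from any countable subset of $K_0$, we construct a countable set $E\subset K_0$ containing it, and a sequence $d_1,d_2,\dots$ in $E$ whose initial segments are independent. We treat each element $e$ of the growing set $E$ in turn. First extend the sequence so that its span in $N$ contains $e$. Then add to $E$ the corresponding set $E_n$, and the finitely many elements of $K_0$ occurring in an expression of $e$ as an element of $(d_1,\dots,d_n)+K_0^2+\tau K_0+aK_0$.

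The ring $A=F[\tau]/(d_1,d_2,\dots)$ and the ideal $K=EA$ then satisfy the hypotheses of Proposition~\ref{prop:idempotent}. Hence $\iota^!\Def(F[\tau]/(E),\tau)=0$. The ring $B$ is the filtered colimit of the rings $F[\tau]/(E)$ obtained in this way, and we conclude by continuity.
\end{proof}

\subsection{Coefficients, duality and examples}

\begin{cor}\label{cor:coeff}
Let $f:X\to Y$ be smoothable lci, with $X$ formally regular or regular noetherian. Let $\E\in\SH(Y)$ lie in the localizing subcategory generated by the dualizable objects. Then the purity transformation $\Sigma^{L_f}f^*\E\to f^!\E$ is invertible. In the notation of \cite{DJK}, the fundamental class thus induces duality isomorphisms
\[
\E(X,v)\simeq\E(X/Y,\langle L_f\rangle-v)
\]
for all $v\in K(X)$.
\end{cor}

\begin{proof}
The functor $f^!$ preserves colimits, by smooth purity and localization. It also commutes with tensoring by dualizable objects.
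\end{proof}

This covers all cellular spectra, in particular algebraic cobordism. It covers the absolute motivic cohomology spectrum as well, which is cellular by the integral Hopkins--Morel theorem of Bachmann and Hopkins \cite[Thm.~7.2]{BaH}.

\begin{ex}\label{ex:witt}
Let $R$ be any perfect $\mathbb F_p$-algebra, and let $\E$ be a cellular spectrum over $\ZZ$. Applying the corollary to $W(R)\to R$ gives a Gysin triangle of cohomology spectra
\[
\E(-1)[-2](R)\longrightarrow\E(W(R))\longrightarrow\E(W(R)[1/p]).
\]
The same holds for every $p$-torsion-free lift of an $\mathbb F_p$-algebra with flat cotangent complex.
\end{ex}

\begin{ex}
Let $R=A_{\inf}(R)/\xi$ be a perfectoid ring, and let $\E$ be as above. By Theorem~\ref{thm:main}, the Gysin map is an equivalence on cohomology with supports:
\[
\E_{V(p)}(-1)[-2](R)\xrightarrow{\ \sim\ }\E_{V(p,\xi)}(A_{\inf}(R)).
\]
\end{ex}

\subsection{Application: a criterion of regularity}

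\begin{thm}\label{thm:converse}
Let $X$ be lci and of finite type over a regular noetherian scheme. Then $X$ is regular if and only if $\eta_i$ is invertible for every regular closed immersion $i$ whose source is an open subscheme of $X$.
\end{thm}

\begin{proof}
One direction is Theorem~\ref{thm:noeth}. For the other, let $x$ be a singular point. Near $x$, write $X=\Spec S/(g_1,\dots,g_c)$, with $S$ regular and $(g_l)$ a regular sequence. After changing generators and shrinking, $g_1=\sum_{l=1}^da_lb_l$ with $d\geq1$ and all $a_l$, $b_l$ vanishing at $x$.

Embed $X$ in $\AA^{2d}_S$ by $(a,b)$. Its ideal is generated by the regular sequence
\[
\textstyle\sum u_lv_l,\quad u-a,\quad v-b,\quad g_2,\dots,g_c.
\]
So $X$ is regularly immersed in the quadric cone $Y=\{\sum u_lv_l=0\}$, and $x$ maps to the vertex $\Spec S\subset Y$.

Let $\cF$ be the cone of the fundamental class of $Y\to\AA^{2d}_S$. By relative purity, it is supported on the vertex. We have
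\[
\AA^{2d}\smallsetminus Y\simeq\GG\times\{\textstyle\sum u_lv_l=1\},
\]
and the second factor is an affine bundle over $\AA^d\smallsetminus0$. Taking direct images to $\Spec S$, we find that $\cF$ is the cone of a map
\[
\un(-1)[-2]\longrightarrow\un(-1)[-2]\oplus\un(-d)[-2d]\oplus\un(-d-1)[-2d-1].
\]
Thus $\cF$ is dualizable over $S$, and $x^*\cF\ne0$, as its $\ell$-adic realization has Euler characteristic $0$ with nonzero cohomology in degree $2d+1$. Corollary~\ref{cor:coeff} gives $x^!\cF\ne0$.

By associativity, the fundamental classes of $X\to Y$ and $X\to\AA^{2d}_S$ cannot both be invertible.
\end{proof}

\end{document}
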